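\documentclass[reqno]{amsart}

\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theoremA}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\msc}[1]{\mathscr{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rows}{rows}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\FPdim}{FPdim}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\pp}{\mathfrak{p}}
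\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}

\title{Polynomial growth of cohomology for finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that extensions in any finite tensor category grow at most polynomially. In particular, every finite-dimensional module over a finite-dimensional Hopf algebra has finite complexity, over any field. This is the numerical consequence of the finite generation conjecture of Etingof and Ostrik, and we obtain it without assuming the conjecture. In positive characteristic we also prove a Dade lemma for all finite tensor categories, and show that the stable category of a braided finite tensor category has Noetherian spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and $\msc{C}$ a finite tensor category over $k$. The basic example is the representation category of a finite-dimensional Hopf algebra. We say that $\msc{C}$ has \emph{polynomial growth} if there is an integer $d$ with
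\[
\dim\Ext^n_{\msc{C}}(X,Y)=O(n^d)\quad\text{for all $X$ and $Y$ in $\msc{C}$}.
\]
Equivalently, all objects of $\msc{C}$ have finite complexity.

Etingof and Ostrik conjectured that the algebra $\Ext^\ast_{\msc{C}}(\one,\one)$ is always finitely generated, and that each $\Ext^\ast_{\msc{C}}(\one,X)$ is a finite module over it \cite[Conjecture 2.18]{EO}. The conjecture implies polynomial growth. It is known for finite group schemes \cite{FS} and supergroup schemes \cite{Dr}, for small quantum groups \cite{GK}, for complex pointed Hopf algebras over abelian groups \cite{AAPW}, and for the higher Verlinde categories \cite{BE}. Negron proved it for the Drinfeld double of any finite group scheme $G$ \cite{N}, and hence, by \cite{NP}, for all categories dual to $\rep(G)$; see also \cite{AN}. Each of these arguments uses the structure of the examples at hand. In \cite{N}, for instance, one embeds $G$ in a smooth algebraic group, whose dimension then enters the bound on the growth of cohomology. For general $\msc{C}$ the conjecture is open \cite{Be}, and we know of no polynomial bound in the literature.

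Our main result requires no structural hypothesis.

\begin{theoremA}[\ref{thm:growth}]
Every finite tensor category has polynomial growth.
\end{theoremA}

The proof takes place in positive characteristic. The characteristic $0$ case follows by reduction modulo a prime.

\begin{corollary}
Let $H$ be a finite-dimensional Hopf algebra over an arbitrary field. Then every finite-dimensional $H$-module has finite complexity, and the even cohomology ring of $H$ has finite Krull dimension.
\end{corollary}

\begin{proof}
Extend scalars and apply Theorem \ref{thm:growth}. The Krull dimension of a commutative algebra is at most its Gelfand--Kirillov dimension.
\end{proof}

We obtain the theorem by constructing periodic objects of bounded length. There are enough of these to give an analogue of Dade's lemma \cite{Da}. Call an endomorphism $\delta$ \emph{exact} if $\ker\delta=\im\delta$.

\begin{theoremA}[\ref{thm:dade}]
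Let $\msc{C}$ be a finite tensor category in positive characteristic. There is a projective object $Q$ with the following property: an object $X$ is projective if and only if every exact endomorphism of $Q$ induces an exact endomorphism of $\Hom_{\msc{C}}(Q,X)$.
\end{theoremA}

For braided $\msc{C}$, exact endomorphisms also detect inclusions of thick tensor ideals in the stable category, and the Balmer spectrum is therefore Noetherian (Theorem \ref{thm:ideals}). Thus they play the role of Carlson's shifted subgroups \cite{Ca} and of the $\pi$-points of Friedlander and Pevtsova \cite{FP}.

\begin{remark}
We do not prove the finite generation conjecture. Our periodicity isomorphisms exist near each point of the spectrum, and on auxiliary objects. We do not show that they come from self-extensions of the unit.
\end{remark}

\subsection{Approach via Schur functors and rank functions}

By passing to the Drinfeld center we may assume that the category is braided. Let $\pp$ be a prime in its stable category. We would like to attach to each object an integer, its ``dimension at $\pp$''. In a symmetric category one can count the rows of the Schur functors which do not vanish on the object. This idea goes back to Deligne \cite{De}, and in positive characteristic to the alternating dimension of Coulembier, Etingof and Ostrik \cite{CEO}.

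In a braided category the symmetric group does not act on $X^{\ot n}$. However, natural endomorphisms of $X\mapsto X^{\ot n}\ot W$ can be restricted to trivial objects $X$, where one does see the symmetric group, and idempotents lift along this restriction. Letting $W$ run over all objects outside of $\pp$, we obtain an integer-valued rank function (Sections \ref{sect:schur} and \ref{sect:rank}).

By the theory of \cite{CB,CL,CGMZ}, such a function gives a homological functor to a length category. The main difficulty is that the simple objects there might have large division rings of endomorphisms. In Section \ref{sect:periodic} we exclude this, after a field extension, by computing the degree of a ``determinant bundle'' on $\mbb{P}^1$ in two ways. We then obtain a periodic object of finite length outside of $\pp$, and polynomial growth follows by a minimal counterexample argument.

\section{Triangular generalities}

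Except in Section \ref{sect:growth}, the field $k$ has characteristic $p>0$. We fix a braided finite tensor category $\msc{Z}$ over $k$ and let $S$ be the sum of its simple objects. We write $X\mid Y$ when $X$ is isomorphic to a direct summand of $Y$. Our general reference is \cite{EGNO}.

\subsection{Stable categories and primes}

Identify $\msc{Z}$ with the category of finite-dimensional modules over a finite-dimensional algebra $A$. The tensor product and duality are exact, hence are given by bimodules. So they extend to the category $\msc{Z}_K$ of finite-dimensional $A_K$-modules, for any field extension $K/k$. The category $\msc{Z}_K$ is braided and rigid, and its simple and projective objects are extended from $\msc{Z}$.

Projectives in $\msc{Z}_K$ are injective and form a tensor ideal. Let $\msc{T}_K$ be the stable category, with shift $\Sigma$. It is the quotient of $D^b(\msc{Z}_K)$ by the perfect complexes, and we use the same symbol for an object, or a bounded complex, and its image in $\msc{T}_K$. An \emph{ideal} of $\msc{T}_K$ is a thick tensor ideal. A proper ideal is \emph{prime} if its complement is closed under $\ot$.

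\begin{lemma}\label{lem:primes}
Let $\msc{I}$ be an ideal in $\msc{T}_K$. If $X\notin\msc{I}$, then some prime which is minimal over $\msc{I}$ does not contain $X$. If $\pp$ is minimal over $\msc{I}$ and $X\in\pp$, then $X\ot Y\in\msc{I}$ for some $Y\notin\pp$.
\end{lemma}

\begin{proof}
Ideals are radical, since $X\mid X\ot X^\ast\ot X$. An ideal which avoids a multiplicative set lies in a prime which avoids it \cite[Lemma 2.2]{Ba}; the proof only uses $X\ot Y\cong Y\ot X$. For the first claim apply this to the powers of $X$, and shrink the prime by Zorn's lemma. For the second, minimality forces the set of all $X^{\ot n}\ot Y$, with $Y\notin \pp$, to meet $\msc{I}$.
\end{proof}

\subsection{Rank functions}

A \emph{rank function} \cite{CL} on a triangulated category $\msc{T}$ is, for us, a function $\rho$ from objects to $\mbb{Z}_{\geq0}$ which is additive on direct sums, is $\Sigma$-invariant, and satisfies $\rho(Y)\leq\rho(X)+\rho(Z)$ for each triangle $X\to Y\to Z$.

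Let $\operatorname{mod}\msc{T}$ be the abelian category of finitely presented functors on $\msc{T}$. The Yoneda embedding $\msc{T}\to\operatorname{mod}\msc{T}$ is homological, and every object of $\operatorname{mod}\msc{T}$ is the image of a morphism in $\msc{T}$.

\begin{theorem}[{\cite[Theorem A]{CGMZ}}]\label{thm:cgmz}
For a rank function $\rho$, the formula
\[
\ell\big(\im(f:X\to Y)\big)=\rho(X)+\rho(Y)-\rho(\cone f)
\]
defines a $\Sigma$-invariant function from $\operatorname{mod}\msc{T}$ to $\mbb{Z}_{\geq 0}$ which is additive on short exact sequences.
\end{theorem}

Our $\ell$ is twice the function of \cite{CGMZ}.

\subsection{Families over the projective line}

A \emph{family} $\mcl{X}$ is a vector bundle on $\mbb{P}^1_K$ with an action of $A$. Families have tensor products and duals, which are computed fiberwise. Each family has fibers $\mcl{X}_c\in\msc{Z}_K$, for $c\in\mbb{P}^1(K)$, and derived sections $\RG(\mcl{X})\in D^b(\msc{Z}_K)$. The functor $\RG$ takes short exact sequences to triangles and commutes with $-\ot W$ for $W$ in $\msc{Z}_K$.

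We say that $\mcl{X}$ \emph{degenerates} to $\mcl{G}$ if it has a finite filtration by $A$-stable subbundles with associated graded $\mcl{G}$. A \emph{split} family is one of the form $\bigoplus_iE_i\ot\OO(d_i)$, with $E_i$ in $\msc{Z}_K$. The socle filtration shows that every family degenerates to a split family in which all $E_i$ are simple.

\subsection{The oriented Brauer category}\label{sect:brauer}

Let $K$ be algebraically closed. Given two words in the letters $\up$ and $\dn$, a \emph{diagram} between them is a partition of all of their letters into pairs, called strands. A strand joins equal letters in the source and target, or opposite letters in the source (a \emph{cap}), or opposite letters in the target (a \emph{cup}). Diagrams compose by concatenation, and we declare a composite which contains a closed loop to be zero. Let $\msc{B}$ be the $K$-linear, additive, idempotent completion of this category. It is a rigid symmetric Krull--Schmidt category with $\End(\up^n)=KS_n$. We write $\alpha_n\in KS_n$ for the antisymmetrizer $\sum_\sigma\operatorname{sgn}(\sigma)\sigma$.

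For $r\geq0$ divisible by $p$ there is a symmetric monoidal functor $F_r:\msc{B}\to\rep(\GL_r)$ with $F_r(\up)=K^r$. Its values are tilting modules. Let $\msc{K}_r$ be the class of objects killed by $F_r$, and $T(\lambda)$ the indecomposable tilting module of highest weight $\lambda$. We use the following facts; see \cite{DP,BEEO} for the first and \cite[Chapter E]{Jan} for the others.
\begin{enumerate}
\item[(B1)] $F_r$ is full, and the morphisms it kills form the tensor ideal generated by $\alpha_{r+1}$. In particular $\msc{K}_{r+p}\subset\msc{K}_r$, and $F_r$ takes distinct indecomposables outside of $\msc{K}_r$ to distinct indecomposables.
\item[(B2)] The indecomposable summands $e_\lambda$ of $\up^n$ are indexed by the $p$-regular partitions of $n$. The multiplicity of $e_\lambda$ is the dimension of the simple $S_n$-module $D^\lambda$. We have $F_r(e_\lambda)=T(\lambda)$ if $\rows(\lambda)\leq r$, and $F_r(e_\lambda)=0$ otherwise.
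\item[(B3)] The restriction of $T(\lambda)$ to a standard Levi subgroup has the indecomposable tilting module of highest weight $\lambda$ as a summand.
\end{enumerate}

For a finite set $I$ of \emph{colors} one defines $\msc{B}_I$ in the same way, with letters $\up_i,\dn_i$ and strands of constant color. Its indecomposables are external products $\boxtimes_ie_i$. A word is \emph{unmixed} if no color occurs in it with both orientations.

\section{Schur functors in a braided category}\label{sect:schur}

Here we explain how to apply an object of $\msc{B}$ to an object of a braided category. In Sections \ref{sect:schur} and \ref{sect:rank} we fix an algebraically closed extension $K$ of $k$ and abbreviate $\msc{Z}=\msc{Z}_K$, $\msc{T}=\msc{T}_K$.

\subsection{The category of operations}

Consider pairs $(w,W)$ of a colored word and an object of $\msc{Z}$. If each letter of $w$ is labeled by an object $X$, we read $\up$ as $X$ and $\dn$ as $X^\ast$, take the tensor product, and tensor on the right with $W$.

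Let $\pi$ be a diagram from $w$ to $w'$. An \emph{operation of shape $\pi$} from $(w,W)$ to $(w',W')$ assigns, to each labeling of the strands of $\pi$ by objects of $\msc{Z}$, a morphism between the corresponding tensor products. We require naturality in the label of each through strand, and extranaturality in the label of each cap and cup. By exactness, an operation is determined by its value when all labels are a projective generator. So operations of shape $\pi$ form a finite-dimensional space.

If the concatenation of two diagrams has no loops, then operations of these shapes compose to an operation of the composite shape \cite{EK}. If it has a loop we declare the composite to be zero. Taking as morphisms the direct sum, over all $\pi$, of the operations of shape $\pi$, we obtain a category. Let $\msc{D}_I$ be its additive idempotent completion, and write $\msc{D}$ when there is one color. These are Krull--Schmidt categories. The braiding allows us to reorder the letters of $w$, up to isomorphism.

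We can prefix a word $v$ to an object $\Phi$ of $\msc{D}_I$, or tensor it on the right with an object $W'$ of $\msc{Z}$, to get $v\ot\Phi\ot W'$. We can also \emph{merge} several colors into one, or \emph{split} a color by substituting $\up_1\oplus\dots\oplus\up_m$ for $\up$, and likewise for $\dn$. All of these constructions are functorial.

Given objects $X=(X_i)_{i\in I}$, we define the \emph{evaluation}
\[
\msc{D}_I\to\msc{Z},\qquad\Phi\mapsto\Phi[X],
\]
by labeling all strands of color $i$ with $X_i^{\oplus p}=X_i\ot K^p$. This is a functor. Indeed, the value of an operation of shape $\pi$ on these labels is the tensor product of its value on the $X_i$ with the action of $\pi$ on mixed tensors of $K^p$. So a loop contributes the factor $p=0$. In the same way one can evaluate only some of the colors.

One can also evaluate at families, fiber by fiber. The resulting maps are algebraic: locally a family is both a quotient and a subbundle of a constant family, and (extra)naturality expresses an operation through its values on these constant families. For an unmixed word all operations are natural transformations of functors which are exact in each variable. This gives:
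\begin{equation}\label{eq:degen}
\parbox{.85\textwidth}{If $\Phi\mid(w,W)$ with $w$ unmixed, and the $X_i$ are filtered objects or families, then $\Phi[X]$ has a filtration with associated graded $\Phi[\operatorname{gr}X]$.}
\end{equation}

\subsection{Restriction and lifts}

Let $\msc{B}_I\boxtimes\msc{Z}$ be the additive idempotent completion of the tensor product of $K$-linear categories. Its indecomposables are external products of indecomposables. We define \emph{restriction}
\[
\res:\msc{D}_I\to\msc{B}_I\boxtimes\msc{Z},\qquad(w,W)\mapsto w\boxtimes W,
\]
by sending an operation $\phi$ of shape $\pi$ to $\pi\ot\phi(\one,\dots,\one)$. Restriction is compatible with prefixing, tensoring, merging and splitting. It is full, since any diagram can be realized by braidings, evaluations and coevaluations. Call $\Phi$ \emph{hidden} if $\res\Phi=0$.

A full functor between Krull--Schmidt categories takes each indecomposable to zero or to an indecomposable, and reflects isomorphisms among those which survive. Hence for $e\in\msc{B}_I$ and $W\in\msc{Z}$ there is a unique object $L(e,W)$, up to isomorphism, which restricts to $e\boxtimes W$ and has no nonzero hidden summand. We call it the \emph{lift}. It is additive in $e$ and $W$, and $L(e,W)\mid\Phi$ whenever $e\boxtimes W\mid\res\Phi$. In particular, if $e'$ is a summand of a word $v$ then
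\begin{equation}\label{eq:mono}
L(e'\ot e,\,W\ot W')\ \mid\ v\ot L(e,W)\ot W'.
\end{equation}

\begin{lemma}\label{lem:twostep}
Take $e_1,e_2\in\msc{B}$ and put $W'=L(e_1,W)[X_1]$. Then
\[
L(e_2,W')[X_2]\ \mid\ L(e_1\boxtimes e_2,W)[X_1,X_2].
\]
\end{lemma}

\begin{proof}
We may assume $e_2$ indecomposable. Let $\Phi=L(e_1\boxtimes e_2,W)$, and restrict only the second color. The result has the form $\bigoplus_e e\boxtimes\Phi_e$, with $e$ running over the indecomposables of $\msc{B}$ and $\Phi_e$ in $\msc{D}$. Here $\res\Phi_{e_2}=e_1\boxtimes W$, so $L(e_1,W)\mid\Phi_{e_2}$. Therefore the partial evaluation $\Phi[X_1,-]\in\msc{D}$ has $e_2\boxtimes W'$ as a summand of its restriction, and so has $L(e_2,W')$ as a summand.
\end{proof}

\subsection{Hidden summands}\label{sect:hidden}

Let $w$ be a word of length $n$, and $\tilde w$ the same word with all letters given distinct colors. Put
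\[
\Pi_w(W)=L(\tilde w,W).
\]
This is a functor of $n$ variables, exact in each. By merging colors we also view it as a summand of $(w,W)$. It restricts to $w\boxtimes W$, so $L(e,W)\mid\Pi_w(W)$ for $e\mid w$. Merging may create hidden summands, and we need to control them.

\begin{lemma}\label{lem:nohidden}
Any hidden summand of $\Pi_w(W)$ is a summand of a sum of objects $(v,W')$ with $v$ shorter than $w$. If $w$ is unmixed, there is no nonzero hidden summand. Consequently, if $e$ is a summand of an unmixed word, then splitting colors takes $L(e,W)$ to $L(e',W)$, where $e'$ is the splitting of $e$.
\end{lemma}

\begin{proof}
In $\End(\Pi_w(W))$ the operations whose shape has a cap span an ideal. By the universal property of the coend $\int^XX^\ast\ot X$, which exists in $\msc{Z}$, each of them factors through a shorter word. The ideal is zero when $w$ is unmixed.

Modulo this ideal, an endomorphism is a sum of natural transformations from the $n$-variable functor $\Pi_w(W)$ to the functors obtained from it by permuting variables. If the endomorphism restricts to zero, then so does each of these transformations. They then lie in the radical of the category with $n$ colors, since their sources and targets have no hidden summands there. So long composites of them vanish. Hence an idempotent which restricts to zero lies in the ideal of caps, and the first two claims follow.

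For the last claim, the splitting of $L(e,W)$ is a summand of a sum of objects $\Pi_{v}(W)$ with $v$ unmixed. So it has no hidden summand.
\end{proof}

Now let $w$ have one color. Let $\tau$ run over the sets of disjoint cups on the letters of $w$, including the empty set, and let $w_\tau$ be the word formed by the remaining letters. Let $\Lambda_\tau\in\msc{Z}$ be the end, over the labels of the cups, of the tensor product of the letters they join. Put $\Lambda=\bigoplus_\tau\Lambda_\tau$, so that $\one\mid\Lambda$. By \eqref{eq:mono} there are decompositions of functors of several variables
\begin{equation}\label{eq:Gamma}
\Pi_{w_\tau}(W)\ot\Lambda\ \cong\ \Pi_{w_\tau}(W\ot\Lambda)\oplus R_\tau(W).
\end{equation}

\begin{lemma}\label{lem:hidden}
Let $J_w(W)$ be a maximal hidden summand of $\Pi_w(W)$ in $\msc{D}$. Then $J_w(W)\mid\bigoplus_\tau R_\tau(W)$.
\end{lemma}

\begin{proof}
Write $J_w(W)=\bigoplus_mJ_m$, where $J_m$ collects the indecomposables which are summands of some $(v,W')$ with $v$ of length $m$, and of none with $v$ shorter. Realize $J_m$ inside a sum of words of length $m$, and decompose the inclusion $J_m\to\Pi_w(W)$ according to shape. A term with a cap factors through a shorter word, so its composite with the projection to $J_m$ lies in the radical of $\End(J_m)$. Hence the sum of the terms without caps is still a split monomorphism.

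Consider the terms without caps whose set of cups is $\tau$. By \eqref{eq:mono} the functor $\Pi_w(W)$ is a summand of $v\ot\Pi_{w_\tau}(W)$, where $v$ consists of the letters joined by $\tau$. By the universal property of the end, these terms factor through $\Pi_{w_\tau}(W)\ot\Lambda_\tau$. So $J_m$ is a summand of the sum of the objects \eqref{eq:Gamma}, over those $\tau$ for which $w_\tau$ has length $m$. By Lemma \ref{lem:nohidden} it has no indecomposable summand in common with $\Pi_{w_\tau}(W\ot\Lambda)$.
\end{proof}

\section{The rank function associated to a prime}\label{sect:rank}

We now count the rows of those Schur functors which survive at a prime, and establish two estimates for the size of a lift.

\subsection{We fix a prime}

Fix a prime $\pp$ of $\msc{T}$. For $X$ in $\msc{Z}$ put
\[
\msc{N}(X)=\{e\in\msc{B}\ :\ L(e,W)[X]\in\pp\text{ for some }W\notin\pp\}.
\]
By \eqref{eq:mono}, if $W$ witnesses $e\in\msc{N}(X)$ then so does $W\ot W'$, for any $W'\notin\pp$. So finitely many such conditions always have a common witness, and $\msc{N}(X)$ is closed under sums, summands, and tensoring with objects of $\msc{B}$. We call a class with these closure properties a \emph{thick ideal}. The unit is not in $\msc{N}(X)$.

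The first part of the next proof is a version of an argument of Deligne \cite{De}. For the second, compare Kleshchev's appendix to \cite{CEO}.

\begin{lemma}\label{lem:finite}
There is a multiple $r$ of $p$, depending only on $p$ and $\FPdim(X)$, with $\msc{K}_r\subset\msc{N}(X)$.
\end{lemma}

\begin{proof}
Let $\lambda=(p-1)\cdot(m,m-1,\dots,1)$, a partition of $n=(p-1)m(m+1)/2$. It is a $p$-core with hook lengths less than $pm$, so $\dim D^\lambda\geq n!/(pm)^n$. For large $m$ this exceeds $(p\FPdim X)^n$, which bounds the length of $(X^{\oplus p})^{\ot n}$. But this tensor power contains $\dim D^\lambda$ copies of $L(e_\lambda,\one)[X]$. So the latter vanishes, and $e_\lambda\in\msc{N}(X)$.

Let $u\in KS_n$ be an idempotent with image $e_\lambda$. By (B1) it suffices to show that some $\alpha_N$ lies in the two-sided ideal of $KS_N$ generated by $u$. Take a power $q>n$ of $p$, let $\nu$ be the partition with $n$ rows of length $q-1$, and let $N=|\nu|$. The Specht module $S^\nu$ has a trivial submodule \cite[Theorem 24.4]{Jam}, so the sign representation is a composition factor of the conjugate Specht module $S^{\nu'}$. By Brauer reciprocity, the projective cover $P$ of the sign representation has all the composition factors of $S^{\nu'}$. As $\nu'$ contains every partition of $n$, every simple $S_n$-module occurs in $P$, and so $uP\neq0$. Realize $P$ as a left ideal of $KS_N$. The submodule generated by $uP$ contains the socle of $P$, which is $K\alpha_N$.
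\end{proof}

\begin{definition}
We let $a(X)$ be the least multiple $r\geq 0$ of $p$ with $\msc{K}_r\subset\msc{N}(X)$.
\end{definition}

For a partition $\lambda$ with $r$ rows, write $\lambda+b$ for $(\lambda_1+b,\dots,\lambda_r+b)$.

\begin{lemma}\label{lem:det}
If $r=a(X)>0$, there is a $p$-regular partition $\lambda$ with $r$ rows such that $e_{\lambda+b}\notin\msc{N}(X)$ for all $b\geq0$. In all cases
\begin{equation}\label{eq:rows}
a(X)=\max\{\rows(\lambda):e_\lambda\notin\msc{N}(X)\}.
\end{equation}
\end{lemma}

\begin{proof}
The formula follows from the first claim and (B2). Let $\msc{M}$ be the category of summands of sums of mixed tensor powers of $K^r$. By (B1), the thick ideals of $\msc{B}$ which contain $\msc{K}_r$ correspond to the thick ideals of $\msc{M}$. A thick ideal contains $T$ if and only if it contains $T\ot T^\ast$. So it is closed under duals, and does not distinguish objects of $\msc{M}$ which differ by a power of $\det$.

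Closing the last strand of $\alpha_{j+1}$ gives $-j\alpha_j$. Hence $\alpha_{r-p+1}$ lies in the tensor ideal generated by $\alpha_r$, and so does the identity of any $e\in\msc{K}_{r-p}$. Since $F_r(\alpha_r)$ factors through $\det$, the module $F_r(e)$ is a summand of $\det\ot Y$ with $Y\in\msc{M}$. That is, $F_r(e)\ot\det^{-1}\in\msc{M}$. By the previous paragraph, the ideal $F_r(\msc{K}_{r-p})$ is therefore stable under tensoring with $\det^{-1}$ and, by duality, with $\det$.

By minimality of $r$ there is an indecomposable $e\in\msc{K}_{r-p}$ outside of $\msc{N}(X)$. All twists $F_r(e)\ot\det^b$ lie in $\msc{M}$ and outside of $F_r(\msc{N}(X))$. Choose a twist $T(\lambda)$ for which all $r$ entries of $\lambda$ are positive. By (B2) it remains to see that $\lambda$ is $p$-regular.

Suppose that $p$ entries of $\lambda$ equal $c$. By (B3) the character $\det^c$ of the corresponding subgroup $\GL_p$ is a summand of a mixed tensor power of $K^p$. As $c>0$, this tensor power has a factor $K^p$. So the trivial module is a summand of $K^p\ot Y$ for some $Y$. Then the evaluation map of $K^p$ splits, which is impossible for a simple module of dimension $p$.
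\end{proof}

\subsection{Additivity}

Put
\[
\rho(X)=a(X\oplus\Sigma X),\qquad|X|=\rho(X\ot S).
\]

\begin{proposition}\label{prop:rank}
The number $a(X)$ depends only on the isomorphism class of $X$ in $\msc{T}$, and is additive on direct sums. The functions $\rho$ and $|-|$ are rank functions on $\msc{T}$ which vanish on $\pp$. Furthermore $|X|>0$ for $X\notin\pp$, and
\begin{equation}\label{eq:bound}
|X\ot Y|\leq\operatorname{length}(Y\ot S)\cdot|X|.
\end{equation}
\end{proposition}

\begin{proof}
We use \eqref{eq:rows}. The functor $L(e_\lambda,W)[-]$ extends to bounded complexes, with the usual signs, as a natural summand of $(X^{\oplus p})^{\ot|\lambda|}\ot W$. So it preserves those chain maps which are invertible in $\msc{T}$, and takes even shifts to even shifts. For $\lambda\neq\emptyset$ it takes $\pp$ to $\pp$. Hence $a$ is well-defined on $\msc{T}$, is $\Sigma^2$-invariant, and vanishes on $\pp$.

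Let $0\to X_1\to X\to X_2\to0$ be exact, and put $r_i=a(X_i)$. Suppose that $\rows(\lambda)>r_1+r_2$. Then $F_{r_1+r_2}(e_\lambda)=0$, so each summand $e_\mu\boxtimes e_\nu$ of the splitting of $e_\lambda$ has $\rows(\mu)>r_1$ or $\rows(\nu)>r_2$. By \eqref{eq:mono} there is a $W\notin\pp$ for which all of the $L(e_\mu\boxtimes e_\nu,W)[X_1,X_2]$ lie in $\pp$. By Lemma \ref{lem:nohidden} their sum is $L(e_\lambda,W)[X_1\oplus X_2]$. So $L(e_\lambda,W)[X]\in\pp$ by \eqref{eq:degen}, and $a(X)\leq r_1+r_2$.

Next we show that $a(X_1\oplus X_2)\geq r_1+r_2$. This is clear if some $r_i$ is zero. Otherwise Lemma \ref{lem:det} provides $\mu$ and $\nu$, with $r_1$ and $r_2$ rows, such that $e_\mu\notin\msc{N}(X_1)$, $e_\nu\notin\msc{N}(X_2)$ and $\mu_{r_1}>\nu_1$. The concatenation $\lambda=(\mu,\nu)$ is $p$-regular. By (B1)--(B3), $e_\mu\boxtimes e_\nu$ is a summand of the splitting of $e_\lambda$. So for any $W\notin\pp$ we have
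\[
L(e_\mu\boxtimes e_\nu,W)[X_1,X_2]\ \mid\ L(e_\lambda,W)[X_1\oplus X_2],
\]
and the left side is not in $\pp$ by Lemma \ref{lem:twostep}. Thus $a$ is additive. Since every triangle in $\msc{T}$ comes from a short exact sequence, $\rho$ and $|-|$ are rank functions. Filtering $Y\ot S$ by simples gives \eqref{eq:bound}.

Finally, suppose $|X|=0$. Filtering $X^\ast$ by simples gives $a(X^\ast\ot X)=0$, so $L(\up,W)[X^\ast\ot X]\in\pp$ for some $W\notin\pp$. Now $L(\up,W)$ is the image of a natural idempotent on $Y\mapsto Y\ot W$ which is the identity at $Y=\one$. By naturality, $\mathrm{ev}\ot W:X^\ast\ot X\ot W\to W$ factors through an object of $\pp$. After tensoring with $X$ this map is a split epimorphism. So $X\ot W\in\pp$, and $X\in\pp$.
\end{proof}

\subsection{Two estimates}

A lift which never falls into $\pp$ cannot be small.

\begin{lemma}\label{lem:lower}
If $e\notin\msc{N}(X)$, there is an $\eta>0$ such that
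\[
\big|L(e,W)[X]\ot Y\big|\geq\eta\,|W\ot Y|\quad\text{for all $W$ and $Y$}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:mono} we may take $Y=\one$. We may also assume that $e$ is the image of an idempotent $u$ on a single word $w$. Put $V=(w,\one)[X]$, and let $\epsilon$ be an idempotent on $(w,W)$ with image $L(e,W)$ and restriction $u\ot1$. Put $U=V^\ast\ot L(e,W)[X]$. The inclusion $L(e,W)[X]\to V\ot W$ is adjoint to a map $g:U\to W$, and $\epsilon[X]$ factors through $V\ot g$. By \eqref{eq:bound} it suffices to prove $|U|\geq|W|$.

Suppose not. With $S'=S\oplus\Sigma S$ we then have $a(U\ot S')<a(W\ot S')$. So there are a partition $\nu$, of size $n$ say, and an object $W_0\notin\pp$ with
\[
U_1=L(e_\nu,W_0)[U\ot S']\in\pp,\qquad W_1=L(e_\nu,W_0)[W\ot S']\notin\pp.
\]
Here $W_1$ is a summand of $((W\ot S')^{\oplus p})^{\ot n}\ot W_0$, with inclusion $i$ and projection $q$. Use the braiding to let $\epsilon$ act on $w$ and the $j$-th tensor factor, and call the resulting morphism $\epsilon_j$. Then $\phi=q\,\epsilon_1\cdots\epsilon_n\,i$ is an endomorphism of $(w,W_1)$ with $\res\phi=u\ot1$.

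Let $g_j$ denote the map induced by $g$ on the $j$-th factor. We have $\epsilon_j[X]=g_jh_j$, where $h_j$ involves only $V$ and the $j$-th factor. By naturality of the braiding, $g_l$ commutes with $h_j$ for $l\neq j$. So
\[
\phi[X]=(q\,g_1\cdots g_n)\,h_1\cdots h_n\,i.
\]
By naturality of $L(e_\nu,W_0)[-]$, the map $q\,g_1\cdots g_n$ factors through $V\ot U_1\in\pp$. By Fitting's lemma, some polynomial in $\phi$ without constant term is an idempotent with restriction $u\ot 1$. Its image contains $L(e,W_1)$ as a summand, and evaluates at $X$ to an object of $\pp$. So $e\in\msc{N}(X)$, a contradiction.
\end{proof}

On the other hand, hidden summands can be made small.

\begin{lemma}\label{lem:upper}
Let $w$ be a word in one color, $\mcl{G}$ a family, and $W_0\notin\pp$. There are $W_1,Y\notin\pp$ such that $W=W_0\ot W_1$ satisfies
\[
\big|\RG\big(J_w(W)[\mcl{G}]\big)\ot Y\big|\leq|W\ot Y|.
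\]
\end{lemma}

\begin{proof}
In the notation of Section \ref{sect:hidden}, put
\[
t(W)=\bigoplus_\tau\Pi_{w_\tau}(W)(S,\dots,S),\qquad R(W)=\bigoplus_\tau R_\tau(W)(S,\dots,S).
\]
Degenerate $\mcl{G}^{\oplus p}$ to a sum of twists of simple objects. Since each $R_\tau(W)$ is exact in each variable, Lemma \ref{lem:hidden} gives a constant $C$, independent of $W$ and $Y$, with
\[
\big|\RG\big(J_w(W)[\mcl{G}]\big)\ot Y\big|\leq C\,|R(W)\ot Y|.
\]
By \eqref{eq:Gamma} we have $t(W)\ot\Lambda\cong t(W\ot\Lambda)\oplus R(W)$. Iterating,
\[
\bigoplus_{i+j=n-1}R(W_0\ot\Lambda^{\ot i})\ot\Lambda^{\ot j}\ \ \Big|\ \ t(W_0)\ot\Lambda^{\ot n}.
\]
As $t(W_0)$ is a summand of an object of the form $W_0\ot X$, \eqref{eq:bound} gives
\[
|t(W_0)\ot\Lambda^{\ot n}|\leq C'\,|W_0\ot\Lambda^{\ot(n-1)}|,
\]
with $C'$ independent of $n$. Take $n>CC'$, choose $(i,j)$ for which the corresponding term in the above sum has minimal rank, and put $W_1=\Lambda^{\ot i}$ and $Y=\Lambda^{\ot j}$. These objects are not in $\pp$, since $\one\mid\Lambda$.
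\end{proof}

\section{Degrees of families and periodic objects}\label{sect:periodic}

We now produce periodic objects. This is done first for primes which satisfy a closure condition with respect to families, and then descended along field extensions.

\subsection{Saturated primes and degrees}

\begin{definition}
A prime $\pp$ of $\msc{T}_K$ is \emph{saturated} if $K$ is algebraically closed, and $\RG(\mcl{F})\in\pp$ for every family $\mcl{F}$ with $\mcl{F}_c\in\pp$ at all $c\in\mbb{P}^1(K)$.
\end{definition}

In this subsection and the next we fix a saturated prime $\pp$ and keep the notation of Section \ref{sect:rank}.

\begin{lemma}\label{lem:uniform}
Let $\mcl{G}$ be a family, and suppose that $e\in\msc{N}(\mcl{G}_c)$ for all $c\in\mbb{P}^1(K)$. Then $\RG(L(e,W)[\mcl{G}])\in\pp$ for some $W\notin\pp$.
\end{lemma}

\begin{proof}
We first claim that if one fiber of a family $\mcl{F}$ lies in $\pp$, then all but finitely many do. Indeed, multiplication by a section of $\OO(1)$ vanishing at the given point shows that $|\RG(\mcl{F}(-n))|$ is independent of $n$. For distinct points $c_1,\dots,c_n$, the sequence $0\to\mcl{F}(-n)\to\mcl{F}\to\bigoplus_i\mcl{F}_{c_i}\to0$ then gives $\sum_i|\mcl{F}_{c_i}|\leq2|\RG(\mcl{F})|$. The claim follows from Proposition \ref{prop:rank}.

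So a witness for $e\in\msc{N}(\mcl{G}_c)$ at one point is a witness at all but finitely many points. Tensor it with witnesses at the remaining points, and apply saturation.
\end{proof}

For a split family $\mcl{E}=\bigoplus_iE_i\ot\OO(d_i)$ put $\deg\mcl{E}=\sum_id_i\,a(E_i)$.

\begin{proposition}\label{prop:degree}
Suppose that two split families $\mcl{E}$ and $\mcl{E}'$ degenerate to the same family $\mcl{G}$, and that $a(\mcl{E}_c)=a(\mcl{G}_c)=a(\mcl{E}'_c)$ for all $c\in\mbb{P}^1(K)$. Then $\deg\mcl{E}=\deg\mcl{E}'$.
\end{proposition}

The idea is that $e_{\lambda+b}$ behaves like $e_\lambda\ot\det^b$. On the pair $(\mcl{E},\mcl{E}')$ the functor $e_{\lambda+b}\boxtimes e_{\lambda+b}^\ast$ acquires the twist $b(\deg\mcl{E}-\deg\mcl{E}')$, whereas on $(\mcl{G},\mcl{G})$ the determinants cancel.

\begin{proof}
Fix a point $0\in\mbb{P}^1(K)$, and add the constant families $\mcl{E}'_0$, $\mcl{E}_0$ and $\mcl{G}_0$ to $\mcl{E}$, $\mcl{E}'$ and $\mcl{G}$ respectively. This preserves the hypotheses and the degrees. So we may assume that
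\[
\mcl{E}=\bigoplus_iE_i\ot\OO(d_i)\quad\text{and}\quad\mcl{E}'=\bigoplus_jE'_j\ot\OO(d'_j)
\]
have the same fiber $E$. Put $r=a(E)$ and $\Delta=\deg\mcl{E}-\deg\mcl{E}'$. We may assume $r>0$ and $\Delta\geq0$. Choose $\lambda$ for $E$ as in Lemma \ref{lem:det}. The module $T(\lambda+b)\ot T(\lambda+b)^\ast$ is independent of $b$, so by (B1)
\[
e_{\lambda+b}\ot e_{\lambda+b}^\ast\cong\xi\oplus\kappa_b,\qquad\kappa_b\in\msc{K}_r,
\]
with $\xi$ independent of $b$. Since $e_\lambda\notin\msc{N}(E)$, we have $\xi\notin\msc{N}(E)$. Below, $\eta$, $C_1$ and $C_2$ are constants which do not depend on $b$.

Fix $b\geq 0$, and put $n=|\lambda+b|$ and $w=\up^n\dn^n$. Choose $W_0\notin\pp$ so that
\begin{enumerate}
\item[(i)] $\RG(L(\kappa_b,W_0)[\mcl{G}])\in\pp$;
\item[(ii)] for all $p$-regular $\nu$ of size at most $n$, we have $L(e_\nu,W_0)[E_i]\in\pp$ whenever $\rows(\nu)>a(E_i)$, and $L(e_\nu^\ast,W_0)[E'_j]\in\pp$ whenever $\rows(\nu)>a(E'_j)$.
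\end{enumerate}
Condition (i) can be met by Lemma \ref{lem:uniform}, since $a(\mcl{G}_c)=r$ for all $c$. Let $W$ and $Y$ be as in Lemma \ref{lem:upper}. By \eqref{eq:mono}, conditions (i) and (ii) hold for $W$ as well. Consider the rank function $s(X)=|X\ot Y|$, for which $s(W)>0$, and the two-colored lift
\[
\Theta=L(e_{\lambda+b}\boxtimes e^\ast_{\lambda+b},W).
\]
Its word is unmixed, so \eqref{eq:degen} gives
\begin{equation}\label{eq:compare}
s\big(\RG(\Theta[\mcl{E},\mcl{E}'])\big)\leq s\big(\RG(\Theta[\mcl{G},\mcl{G}])\big).
\end{equation}

We bound the right side from above. After merging the two colors, $\Theta$ is a summand of $\Pi_w(W)$ with restriction $(\xi\oplus\kappa_b)\boxtimes W$. So it decomposes as
\begin{equation}\label{eq:merge}
L(\xi,W)\oplus L(\kappa_b,W)\oplus J,\qquad J\mid J_w(W).
\end{equation}
The first term is a summand of a sum of objects $(v,W)$, over a finite list of words which is independent of $b$. By \eqref{eq:bound} it contributes at most $C_1s(W)$. The second term contributes $0$ by (i), and the third at most $s(W)$ by Lemma \ref{lem:upper}. So the right side of \eqref{eq:compare} is at most $(C_1+1)s(W)$.

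We bound the left side from below. By Lemma \ref{lem:nohidden}, the family $\Theta[\mcl{E},\mcl{E}']$ is the direct sum of the terms
\[
L\big((\boxtimes_ie_{\mu^i})\boxtimes(\boxtimes_je^\ast_{\nu^j}),W\big)[E_i,E'_j]\ot\OO(d),\qquad d=\sum_id_i|\mu^i|-\sum_jd'_j|\nu^j|,
\]
where $\boxtimes_ie_{\mu^i}$ and $\boxtimes_je_{\nu^j}$ run over the summands of the two splittings of $e_{\lambda+b}$. By (ii) and \eqref{eq:mono}, the fiber of such a term lies in $\pp$ unless $\rows(\mu^i)\leq a(E_i)$ and $\rows(\nu^j)\leq a(E_j')$ for all $i$ and $j$. In that case $\boxtimes_iT(\mu^i)$ is a summand of the restriction of $T(\lambda)\ot\det^b$ to $\prod_i\GL_{a(E_i)}\subset\GL_r$. So $0\leq|\mu^i|-b\,a(E_i)\leq|\lambda|$, and similarly for the $\nu^j$. It follows that $d\geq b\Delta-C_2$.

Suppose that $b\Delta>C_2$. Since $\RG(X\ot\OO(d))=X^{\oplus(d+1)}$ for $d\geq0$, the left side of \eqref{eq:compare} is at least $(b\Delta-C_2)\,s(\Theta[E,E])$. By \eqref{eq:merge} and Lemma \ref{lem:lower},
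\[
s(\Theta[E,E])\geq s(L(\xi,W)[E])\geq\eta\,s(W).
\]
Hence $\eta(b\Delta-C_2)\leq C_1+1$. As $b$ is arbitrary, $\Delta=0$.
\end{proof}

\subsection{The periodic object at a saturated prime}

Let $\ell$ be the additive function on $\operatorname{mod}\msc{T}$ attached to $\rho$ by Theorem \ref{thm:cgmz}. Let $\msc{L}$ be the Serre quotient of $\operatorname{mod}\msc{T}$ by the objects with $\ell=0$, and $H:\msc{T}\to\msc{L}$ the resulting homological functor. The category $\msc{L}$ is $K$-linear. Since $\ell$ is integer-valued, each object of $\msc{L}$ has finite length, bounded by its value of $\ell$. In particular $H(X)$ has length at most $2\rho(X)$.

\begin{proposition}\label{prop:schur}
Every simple object $N$ of $\msc{L}$ has $\End(N)=K$.
\end{proposition}

\begin{proof}
Suppose $t\in\End(N)$ is not a scalar. By the construction of the Serre quotient, the endomorphisms $1$ and $t$ are represented by two maps $N_1\rightrightarrows N_0$ in $\operatorname{mod}\msc{T}$. Choose an epimorphism $U_1\to N_1$ and a monomorphism $N_0\to U_0$ with $U_1,U_0$ in $\msc{T}$, and lift the two composites to maps $g_0,g_1:U_1\to U_0$ in $\msc{Z}$. Choose also an embedding $\iota:U_1\to P$ into a projective. With $x_0,x_1$ the coordinates on $\mbb{P}^1$, define a family $\mcl{Y}$ by the exact sequence
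\[
0\to U_1\ot\OO(-1)\xrightarrow{(x_0g_0+x_1g_1,\ \iota)}(U_0\ot\OO)\oplus(P\ot\OO(-1))\to\mcl{Y}\to0.
\]
In $\msc{T}$ the fiber at $c=(c_0:c_1)$ is the cone of $c_0g_0+c_1g_1$. Since $c_0+c_1t$ is invertible, the image of this map in $\msc{L}$ is $N$. So, with $u_i=\rho(U_i)$,
\[
\rho(\mcl{Y}_c)=y:=u_0+u_1-\ell(N)\quad\text{for all }c\in\mbb{P}^1(K).
\]

For $m\geq0$ the object $\RG(\mcl{Y}(m))$ is the cone of a map $U_1^{\oplus m}\to U_0^{\oplus(m+1)}$, and $\RG(\mcl{Y}(-m-1))$ is a shift of the cone of a map $U_1^{\oplus(m+1)}\to U_0^{\oplus m}$. Both maps are bidiagonal matrices in $g_0$ and $g_1$, so both have image $N^{\oplus m}$ in $\msc{L}$. Hence
\begin{equation}\label{eq:ranks}
\rho\big(\RG(\mcl{Y}(m))\big)=my+u_0,\qquad\rho\big(\RG(\mcl{Y}(-m-1))\big)=my+u_1.
\end{equation}

For $m\gg0$ there are exact sequences of families
\begin{gather*}
0\to H^0(\mcl{Y}(m-1))\ot\OO(-m-1)\to H^0(\mcl{Y}(m))\ot\OO(-m)\to\mcl{Y}\to0,\\
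0\to\mcl{Y}\to H^1(\mcl{Y}(-m-2))\ot\OO(m)\to H^1(\mcl{Y}(-m-1))\ot\OO(m+1)\to0.
\end{gather*}
The first is the standard resolution of a vector bundle on $\mbb{P}^1$, and the second is dual to the standard resolution of the dual bundle. They are functorial, hence $A$-linear. Tensor them with $\one\oplus\Sigma\one$ and write the results as
\[
0\to\mcl{U}_1\to\mcl{U}_0\to\mcl{Y}'\to0,\qquad0\to\mcl{Y}'\to\mcl{V}_0\to\mcl{V}_1\to0.
\]
By \eqref{eq:ranks}, the function $a$ is additive along every fiber of both sequences. So Proposition \ref{prop:degree} applies to $\mcl{U}_0\oplus\mcl{V}_1$ and $\mcl{U}_1\oplus\mcl{V}_0$, both of which degenerate to $\mcl{U}_1\oplus\mcl{Y}'\oplus\mcl{V}_1$. It says that the two numbers
\begin{align*}
\deg\mcl{U}_0-\deg\mcl{U}_1&=-m(my+u_0)+(m+1)((m-1)y+u_0)=u_0-y,\\
\deg\mcl{V}_0-\deg\mcl{V}_1&=m((m+1)y+u_1)-(m+1)(my+u_1)=-u_1
\end{align*}
are equal. Thus $\ell(N)=0$, which is absurd.
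\end{proof}

\begin{theorem}\label{thm:periodic}
Let $\pp$ be a saturated prime of $\msc{T}_K$. There is an exact sequence $0\to M\to P\to M\to0$ in $\msc{Z}_K$, with $P$ projective, such that $M\notin\pp$ and $M\ot X$ is projective for all $X\in\pp$. The length of $P$ is bounded independently of $K$ and $\pp$.
\end{theorem}

\begin{proof}
Let $I$ be the injective hull, in $\operatorname{Ind}\msc{L}$, of the sum of the simple objects of $\msc{L}$. Put $h(X)=\Hom(H(X),I)$. This is a $K$-linear cohomological functor on $\msc{T}$. By Proposition \ref{prop:schur}, the dimension of $h(X)$ is the length of $H(X)$, so it is at most $2\rho(X)$. The shift induces a $K$-linear autoequivalence of $\msc{L}$, which permutes the simples and so preserves $I$. Therefore $h\circ\Sigma\cong h$.

The dual of $h$ extends to a coproduct-preserving homological functor on the stable category of all $A_K$-modules \cite[\S2]{Kr}. Dualizing again and applying Brown representability, we find an $A_K$-module $M$ with $h\cong\underline{\Hom}(-,M)$ on $\msc{T}$. We may assume that $M$ has no projective summands. Then $\Hom(S,M)=\underline{\Hom}(S,M)$ has dimension at most $2\rho(S)$, which is bounded independently of $K$ and $\pp$ by Lemma \ref{lem:finite}. So the injective hull $P$ of $M$ has bounded length, and $M$ lies in $\msc{Z}_K$.

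By Yoneda's lemma $\Sigma M\cong M$ in $\msc{T}$. As neither $P/M$ nor $M$ has projective summands, $P/M\cong M$. For $X\in\pp$ we have $\underline{\Hom}(Y,M\ot X)\cong h(Y\ot X^\ast)=0$ for all $Y$, so $M\ot X$ is projective. Finally $\rho(S)=|\one|>0$, so $h\neq0$ and $h(M)=\underline{\End}(M)\neq0$. Thus $M\notin\pp$.
\end{proof}

\subsection{Changing the base field}

Call a prime $\pp$ of $\msc{T}_K$ \emph{periodic} if there is an $M\notin\pp$ with $\Sigma M\cong M$ in $\msc{T}_K/\pp$. Saturated primes are periodic, by Theorem \ref{thm:periodic}. An \emph{extension} of $\pp$ is a prime of $\msc{T}_{K'}$, for a field extension $K'/K$, whose preimage in $\msc{T}_K$ is $\pp$.

\begin{lemma}\label{lem:descent}
Let $G:\msc{T}_{K'}\to\msc{T}_K/\pp$ be an exact functor with $G(X\ot W_{K'})\cong G(X)\ot W$ for all $X\in\msc{T}_{K'}$ and $W\in\msc{T}_K$. Let $\pp'$ be a prime which is minimal over the ideal
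\[
\msc{I}=\{X:G(X\ot Y)=0\text{ for all }Y\}.
\]
Then $\pp'$ is an extension of $\pp$. If $\pp'$ is periodic, so is $\pp$.
\end{lemma}

\begin{proof}
If $W\in\pp$ then $W_{K'}\in\msc{I}$. If $W\notin\pp$, then $X\ot W_{K'}\in\msc{I}$ implies $X\in\msc{I}$, so $W_{K'}\notin\pp'$ by Lemma \ref{lem:primes}.

Suppose that $M\notin\pp'$ and that $M\leftarrow M_1\to\Sigma M$ are maps with cones in $\pp'$. By Lemma \ref{lem:primes}, after tensoring with an object outside of $\pp'$ we may assume that the cones lie in $\msc{I}$. As $M\notin\msc{I}$, some $G(M\ot Y)$ is nonzero, and this object is isomorphic to its shift.
\end{proof}

\begin{proposition}\label{prop:saturate}
Every prime of $\msc{T}_k$ has a saturated extension, and every prime of $\msc{T}_k$ is periodic.
\end{proposition}

\begin{proof}
Given a prime $\pp$ of $\msc{T}_K$, we use Lemma \ref{lem:descent} to build two kinds of extensions.

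First, for $K'/K$ finite, take $G$ to be restriction of scalars. Then $G(\one)\neq0$, so $\msc{I}$ is proper and we obtain an extension of $\pp$ to $K'$.

Second, suppose that $K$ is algebraically closed and that a family $\mcl{F}$ violates saturation. That is, $\mcl{F}_c\in\pp$ for all $c\in\mbb{P}^1(K)$ but $\RG(\mcl{F})\notin\pp$. Let $K'=K(t)$ be the function field of $\mbb{P}^1$. The category $D^b(\msc{Z}_{K'})$ is the quotient of the bounded derived category of coherent sheaves of $A$-modules on $\mbb{P}^1$ by the complexes with torsion cohomology \cite{Mi}. The functor $\mcl{X}\mapsto\RG(\mcl{X}\ot\mcl{F})$, with values in $\msc{T}_K/\pp$, kills torsion sheaves by our assumption on the fibers. It also kills constant families of projectives. So it induces a functor $G$ as in Lemma \ref{lem:descent}. The object $G(\mcl{F}_t\ot\mcl{F}_t^\ast)$ has $\RG(\mcl{F})$ as a summand, so $\mcl{F}_t\notin\msc{I}$. By Lemma \ref{lem:primes} we obtain an extension $\pp'$ with $\mcl{F}_t\notin\pp'$. As $t\in\mbb{P}^1(K')$, the family $\mcl{F}$ no longer violates saturation.

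Iterate these steps transfinitely, taking unions of fields and of primes at limit ordinals. A family which does not violate saturation at one stage does not violate it at any later stage. So, starting from any stage, we can reach an algebraically closed stage at which no family defined at the start violates saturation. Repeat this countably many times. Every family over the union is defined at an earlier stage, so the union is saturated.

If the initial prime were not periodic, then no prime in the chain would be. At successor stages this is Lemma \ref{lem:descent}. At limit stages it holds because a pair of maps $M\leftarrow M_1\to\Sigma M$ is defined at an earlier stage. This would contradict Theorem \ref{thm:periodic}.
\end{proof}

\section{Polynomial growth for finite tensor categories}\label{sect:growth}

Let $\msc{C}$ be a finite tensor category over an algebraically closed field $k$ of any characteristic. We can now prove our main result.

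\begin{theorem}\label{thm:growth}
There is an integer $d$ such that $\dim\Ext^n_{\msc{C}}(X,Y)=O(n^d)$ for all $X$ and $Y$ in $\msc{C}$.
\end{theorem}

\subsection{Preliminaries for Theorem \ref{thm:growth}: The Drinfeld center}\label{sect:center}

The center $\msc{Z}=Z(\msc{C})$ is a braided finite tensor category, and the forgetful functor $F:\msc{Z}\to\msc{C}$ is a surjective tensor functor \cite[\S7.13]{EGNO}. Hence $F$ preserves projectives \cite[Theorem 2.5]{EO}. Its right adjoint $I$ is therefore exact. The functor $I$ also preserves injectives, and satisfies $I(X\ot F(M))\cong I(X)\ot M$.

To prove the theorem it suffices to find a projective resolution of $\one$ in $\msc{C}$ whose terms have polynomially bounded length, since tensoring with $X$ then gives such a resolution of $X$. As $F$ is exact and preserves projectives, it suffices to find one in $\msc{Z}$.

\subsection{Proof of Theorem \ref{thm:growth}}

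\begin{proof}
Suppose first that $k$ has positive characteristic. For $X$ in $\msc{T}=\msc{T}_k$ put $b_n(X)=\dim\Hom_{\msc{T}}(S,\Sigma^nX)$. Let $\msc{I}$ consist of those $X$ for which $b_n(X)$, $n\geq0$, is bounded by a polynomial. This is a thick subcategory. It is an ideal, since $\Hom_{\msc{T}}(S,\Sigma^nX\ot Y)\cong\Hom_{\msc{T}}(S\ot Y^\ast,\Sigma^nX)$ and $S\ot Y^\ast$ is filtered by simples.

Suppose that $\msc{I}\neq\msc{T}$, and let $\pp$ be a prime which is minimal over $\msc{I}$. By Proposition \ref{prop:saturate} there are an object $M\notin\pp$ and maps $M\leftarrow M_1\to\Sigma M$ with cones in $\pp$. By Lemma \ref{lem:primes}, after tensoring with an object outside of $\pp$ we may assume that the cones lie in $\msc{I}$. The long exact sequences then give a polynomial $f$ with
\[
b_{n+1}(M)\leq b_n(M)+f(n)\quad\text{for all }n\geq0.
\]
So $M\in\msc{I}\subset\pp$, a contradiction. Hence $\msc{I}=\msc{T}$. In particular $\dim\Ext^n_{\msc{Z}}(\one,S)$ is polynomially bounded, and so are the lengths in the minimal projective resolution of $\one$.

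Now suppose that $k$ has characteristic $0$. Write $\msc{C}$ as the category of finite-dimensional modules over a basic algebra $B$, so that $\one$ is one-dimensional, and let $X$ be the sum of the simple modules. The tensor product is given by a $(B,B\ot_kB)$-bimodule which is projective on the right, and the associativity and unit constraints are given by bimodule isomorphisms. These data, the module $X$, and the left and right duals of the module $B$ with their evaluation and coevaluation maps, are all defined over a finitely generated subring $R\subset k$. After enlarging $R$ we may assume that all of these modules are $R$-free, that the bimodule is projective on the right, and that the constraints are invertible over $R$.

Specialize along a map from $R$ to the algebraic closure of a finite field. We obtain an algebra $B_0$ whose finite-dimensional modules form a monoidal category, with biexact tensor product and simple unit, in which $B_0$ has left and right duals. Every object is the cokernel of a map between free modules. By exactness it then has left and right duals, namely the kernels of the transposed maps. So this is a finite tensor category in positive characteristic. Ranks in the bar complex can only drop under specialization, so
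\[
\dim\Ext^n_B(\one,X)\leq\dim\Ext^n_{B_0}(\one,X_0).
\]
The right side is polynomially bounded by the first part of the proof, and so the minimal projective resolution of $\one$ in $\msc{C}$ has polynomially bounded lengths.
\end{proof}

\begin{remark}
A projective resolution of $\one$ acts on any object of an exact $\msc{C}$-module category to give a projective resolution of that object. So the same exponent $d$ works for all exact $\msc{C}$-module categories.
\end{remark}

\section{Detection of ideals and of projectivity}

We return to characteristic $p$, and use the uniform bound in Theorem \ref{thm:periodic} to replace field extensions by a single variety over $k$.

\subsection{Braided categories}

For a projective object $Q$ of $\msc{Z}$, let $\mcl{V}$ be the set of exact endomorphisms of $Q$. It is a locally closed subvariety of $\End(Q)$. For $X$ in $\msc{Z}$ put
\[
\mcl{V}(X)=\{\delta\in\mcl{V}:X\ot\ker\delta\text{ is not projective}\}.
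\]
The homology of $\delta$ on $\Hom(S,X\ot Q)$ is $\Ext^1(S,X\ot\ker\delta)$. So $\mcl{V}(X)$ is closed in $\mcl{V}$, and is cut out by the same determinantal equations over any extension of $k$.

\begin{theorem}\label{thm:ideals}
Let $\msc{Z}$ be a braided finite tensor category in positive characteristic. For a suitable projective $Q$, an object $X$ lies in the ideal of $\msc{T}_k$ generated by $Y$ if and only if $\mcl{V}(X)\subset\mcl{V}(Y)$. The Balmer spectrum of $\msc{T}_k$ is Noetherian.
\end{theorem}

\begin{proof}
Choose a projective $Q_0$ such that every $P$ arising in Theorem \ref{thm:periodic} is a summand of $(Q_0)_K$, and put $Q=Q_0^{\oplus2}$. If $(Q_0)_K=P\oplus P'$, then an exact endomorphism $\delta$ of $P$ gives the exact endomorphism
\begin{equation}\label{eq:pad}
\delta\oplus\delta\oplus\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\quad\text{of}\quad Q_K=P\oplus P\oplus(P'\oplus P').
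\end{equation}

The objects $X$ with $\mcl{V}(X)\subset\mcl{V}(Y)$ form an ideal, which gives one implication. Suppose that $X$ is not in the ideal generated by $Y$. Take a prime which contains $Y$ but not $X$, pass to a saturated extension, and let $M$ be as in Theorem \ref{thm:periodic}. Then $Y\ot M$ is projective and $X\ot M$ is not. By \eqref{eq:pad} the variety $\mcl{V}(X)\setminus\mcl{V}(Y)$ has a point over an extension of $k$, hence is nonempty.

It follows that principal ideals, or equivalently supports of objects in the sense of \cite{Ba}, satisfy the descending chain condition. Every closed subset of the spectrum is an intersection of supports, and supports are closed under finite intersections. So every closed subset is a support, and the spectrum is Noetherian.
\end{proof}

\subsection{Arbitrary finite tensor categories}

\begin{theorem}\label{thm:dade}
Let $\msc{C}$ be a finite tensor category in positive characteristic. There is a projective object $Q$ such that an object $X$ is projective if and only if every exact endomorphism of $Q$ induces an exact endomorphism of $\Hom_{\msc{C}}(Q,X)$.
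\end{theorem}

\begin{proof}
A projective $X$ is injective, so it has the stated property for any $Q$. Suppose that $X$ is not projective, and use the notation of Section \ref{sect:center}. By duality $\Ext^1_{\msc{C}}(\one,Y\ot X)\neq0$ for some $Y$, and by adjunction $I(Y\ot X)$ is not projective. Theorem \ref{thm:ideals}, applied to this object and to $0$, gives an exact endomorphism of a fixed projective $P$ of $\msc{Z}$, with kernel $M$, such that
\[
I(Y\ot X)\ot M\cong I(Y\ot X\ot F(M))
\]
is not projective. So $X\ot F(M)$ is not projective.

Let $S_{\msc{C}}$ be the sum of the simples of $\msc{C}$, and put $N=S_{\msc{C}}\ot F(M^\ast)$ and $Q=S_{\msc{C}}\ot F(P^\ast)$. Left and right duals agree in $\msc{Z}$, so $\Ext^1_{\msc{C}}(N,X)\neq0$. The projective $Q$ does not depend on $X$, and there is an exact sequence $0\to N\to Q\to N\to0$. The composite $Q\to N\to Q$ is an exact endomorphism, and its homology on $\Hom_{\msc{C}}(Q,X)$ is $\Ext^1_{\msc{C}}(N,X)$.
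\end{proof}

\end{document}
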